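\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ul}{{\underline{\lambda}}}
\newcommand{\um}{{\underline{\mu}}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\renewcommand{\S}{\mathcal{S}}

\begin{document}

\title{Cluster monomials, Satake fibres and webs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kamnitzer realized the invariants in a tensor product of minuscule representations as the middle homology of a variety of Hecke modifications, the proposed home of a symplectic knot homology. The components of its compact core give a basis of invariants, the Satake basis. We prove that the Satake basis contains every cluster monomial, for any semisimple group and any number of tensor factors. In particular, so does the Mirkovi\'c--Vilonen basis. For $SL_3$ we prove that every cluster monomial is also a non-elliptic web, as conjectured by Fomin and Pylyavskyy for the Grassmannians $\Gr(3,n)$. The first proof uses degeneration in the Beilinson--Drinfeld Grassmannian, and the second uses an intersection pairing on webs.
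\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a simply connected semisimple complex group. Given dominant weights $\ul=(\lambda_1,\dots,\lambda_n)$, write $V^\ul=V_{\lambda_1}\otimes\dots\otimes V_{\lambda_n}$ and $\Inv(\ul)=(V^\ul)^G$.

For minuscule weights, Kamnitzer \cite{Ka1} used the Beilinson--Drinfeld Grassmannian of the dual group $G^\vee$ to build a family of smooth affine varieties with middle homology $\Inv(\ul)$. It includes the families from which Seidel--Smith \cite{SS} and Manolescu \cite{M} obtained knot homologies (see \cite{AS,AHM} for later work). He proposed that Lagrangians in the fibres should categorify $\Inv(\ul)$ for every $G$. When the $n$ points of the base collide, the fibre retracts onto the half-dimensional \emph{Satake fibre}
\[
Q(\ul)=\big\{L_0\overset{\lambda_1}{\longrightarrow}L_1\overset{\lambda_2}{\longrightarrow}\cdots\overset{\lambda_n}{\longrightarrow}L_n=L_0\big\},
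\]
a variety of polygons in the affine Grassmannian. Its top-dimensional components give the \emph{Satake basis} of $\Inv(\ul)$, which makes sense for all dominant weights \cite{FKK,GS1}.

One would like to know which invariants are carried by a single irreducible cycle. For $SL_2$ they are the crossingless matchings, which also index the Lagrangians of Seidel and Smith. For larger groups the matchings do not span, and there are two standard ways to write down more invariants. The ring $R_n=\bigoplus_\ul\Inv(\ul)$ has a cluster structure \cite{FG,GS2}, which supplies the cluster monomials. For $SL_3$ there is also Kuperberg's basis of non-elliptic webs \cite{Ku}. The Satake basis, the web basis and the dual canonical basis are all different \cite{KK,FKK,BKK}.

We prove the following statements, in which cluster monomials are taken up to scalar.
\begin{enumerate}
\item For every $G$ and every $n\ge3$, each cluster monomial in $R_n$ is the class of one irreducible component of a Satake fibre (Theorem \ref{th:satake}).
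\item Each cluster monomial in the coordinate ring of a maximal unipotent subgroup of $G$ belongs to the Mirkovi\'c--Vilonen basis (Corollary \ref{th:MV}).
\item For $G=SL_3$, each cluster monomial in $R_n$ is a non-elliptic web. The same holds in the coordinate ring of the Grassmannian $\Gr(3,n)$, for all $n$ (Theorem \ref{th:web} and Corollary \ref{th:FP}).
\end{enumerate}
The scalar is $1$ in (ii), and it is $\pm1$ for $\Gr(3,n)$ (Remark \ref{rem:scalar}). Thus each cluster monomial of minuscule weight $\ul$ is represented by an irreducible component of the core of Kamnitzer's variety. For $SL_3$ that component is homologous, up to a scalar, to the cycle of a single web.

Statement (ii) was a conjecture; see \cite{AK} and \cite{Ka2}. Baumann, Gaussent and Littelmann \cite{BGL} proved it for the monomials of certain initial seeds. Statement (iii) for $\Gr(3,n)$ was conjectured by Fomin and Pylyavskyy \cite{FP}. To our knowledge it was known only in finite type and, by work of Fraser \cite{Fr}, for $n=9$. The analogous statements are theorems for the dual semicanonical basis \cite{GLS}, the theta basis \cite{GHKK} and the dual canonical basis \cite{KKKO,Q2}.

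Both of our proofs go by induction on mutations. The framework, in section 2, is taken from Qin's work on triangular bases \cite{Q1,Q2}: one follows the top and bottom terms of basis elements in a seed and in all of its shifts at once. Qin controls the remaining terms by quantum triangularity, which is not available for our two bases. In section 3 we replace it by positivity, which comes from letting points collide in Kamnitzer's family, and we prove (i) and (ii). For webs we have no such positivity. In section 4 we replace it by an intersection number, which can be read as a filtration in either of its two arguments, and we prove (iii).

We make no claims here about Floer homology, or about the other conjectures of \cite{FP}.

\section{Bases and mutation}

\subsection{Seeds}
Let $\U$ be a skew-symmetrizable upper cluster algebra over $\C$, with its frozen variables inverted. A seed $t$ consists of variables $x_1,\dots,x_m$ and of the columns $b_k\in\Z^m$ of the exchange matrix, one for each mutable index $k$. We assume that the $b_k$ are linearly independent, and we put $y_k=x^{b_k}$. A \emph{monomial of $t$} is an element $x^D$ with $D_k\ge0$ for all mutable $k$. The cluster monomials are the monomials of the various seeds.

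For $f\in\U$, let $\supp_tf\subset\Z^m$ be the set of exponents in its Laurent expansion. Write $h\preceq g$ if $h-g$ is a sum of vectors $b_k$. We say that $f$ is \emph{pointed}, of \emph{degree} $g$, if $g$ is the greatest element of $\supp_tf$. Negating all the $b_k$ gives the \emph{opposite} seed, which has the same mutations. The corresponding notions for the opposite seed are called \emph{copointed} and \emph{codegree}.

The mutation $t'=\mu_kt$ is defined by $x_kx_k'=x^{[-b_k]_+}(1+y_k)$. We identify the exponent lattice of $t'$ with that of $t$, using the basis $e_j'=e_j$ for $j\ne k$ and $e_k'=[-b_k]_+-e_k$. Write $X^g$ for the Laurent monomial in the variables of $t'$ with exponent $g$. Subscripts on vectors always refer to the basis $e_j$. Then
\begin{equation}\label{eq:mut}
x^g=X^g(1+y_k)^{g_k},\qquad b_k'=-b_k,\qquad b_l'=b_l+[(b_l)_k]_+\,b_k\quad(l\ne k).
\end{equation}
Define a bijection of $\Z^m$ by $\varphi(g)=g+[g_k]_+b_k$.

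\subsection{Shifts}
A seed $t^+$ is the \emph{shift} of $t$ if its mutable variables $x_k^+$ have degrees $-e_k$ in $t$, modulo the frozen coordinates. We define $t^-$ in the same way using codegrees. We use the following results. Part (i) is from \cite{FZ,GHKK} and part (ii) is \cite[Proposition 5.1.4]{Q1}. Both apply equally to opposite seeds.

\begin{Theorem}\label{th:cluster}
Let $t'=\mu_kt$.
\begin{enumerate}
\item Every cluster variable is pointed in every seed. If it has degree $g$ in $t$, then it has degree $\varphi(g)$ in $t'$.
\item If $t^+$ exists, then $(t')^+$ exists and is obtained from $t^+$ by one mutation.
\end{enumerate}
\end{Theorem}

Call a set $\S$ of seeds \emph{closed} if $t^+$ and $t^-$ exist and lie in $\S$ for all $t\in\S$. By (ii), the seeds adjacent to the members of a closed set form another closed set. To prove that all seeds have some property, it is therefore enough to check it on one nonempty closed set, and to show that it passes from any closed set to the adjacent seeds.

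For $g\in\Z^m$, put
\[
J_g=(\text{frozen monomial})\cdot\prod_{k\text{ mutable}}x_k^{[g_k]_+}(x_k^+)^{[-g_k]_+},
\]
with the frozen monomial chosen so that $J_g$ has degree $g$. The $k$th coordinates of the degrees of its factors are all $\ge0$ or all $\le0$. Hence
\begin{equation}\label{eq:add}
\varphi(g)=\sum\varphi(\deg u),
\end{equation}
where $u$ runs over the factors of $J_g$ with multiplicity.

\begin{Lemma}\label{th:edge}
Let $f\in\U$ be pointed of degree $g$ in $t$. If every element of $\supp_{t'}f$ is $\preceq\varphi(g)$ in the order of $t'$, then $f$ is pointed of degree $\varphi(g)$ in $t'$.
\end{Lemma}

\begin{proof}
By \eqref{eq:mut}, mutation acts separately on the parts of $f$ supported on the cosets of $\Z b_k$. The part on $g+\Z b_k$ is $x^gp(y_k)=X^gp(y_k)(1+y_k)^{g_k}$, for a nonzero polynomial $p$. This is Laurent in $t'$, so $p(y)(1+y)^{g_k}$ is a polynomial, of some degree $s\ge[g_k]_+$. Thus $\supp_{t'}f$ contains $g+sb_k=\varphi(g)-(s-[g_k]_+)b_k'$. The hypothesis forces $s=[g_k]_+$.
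\end{proof}

\subsection{Adapted seeds}
Fix a basis $\B$ of $\U$. A seed is \emph{good} if each of its monomials is proportional to an element of $\B$. It is \emph{adapted} if it is good, the elements of $\B$ are pointed with distinct degrees, and they are copointed with distinct codegrees.

\begin{Lemma}\label{th:step}
Let $t$ be adapted.
\begin{enumerate}
\item If $f$ is pointed of degree $g$, then all basis elements occurring in $f$ have degree $\preceq g$, and one of them has degree $g$. In particular, the basis element of degree $g$ occurs in $J_g$.
\item Every seed $\mu_kt$ is good.
\end{enumerate}
\end{Lemma}

\begin{proof}
Among the basis elements occurring in $f$, take one of maximal degree. Its top term cannot cancel, so its degree lies in $\supp_tf$. This gives (i).

A monomial of $\mu_kt$ has the form $z=x^g(1+y_k)^a$ with $a=-g_k\ge0$. By (i) and its opposite, a basis element $b$ occurring in $z$ is supported between $g+ab_k$ and $g$. So $b=x^gp(y_k)$ with $\deg p\le a$. Since $b=X^gp(y_k)(1+y_k)^{-a}$ is Laurent in $\mu_kt$, it is proportional to $z$.
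\end{proof}

The next lemma will start both inductions. Suppose that $\U$ is graded, that the cluster variables and the elements of $\B$ are homogeneous, and that the Laurent monomials of weight zero in $t$ are exactly those in the $y_k$. Suppose also that we can express elements of $\U$ as rational functions in some auxiliary coordinates, on which a monomial order is given.

\begin{Lemma}\label{th:sep}
Assume that the leading monomials of the $y_k$ are multiplicatively independent and smaller than $1$, and that distinct basis elements of the same weight have distinct leading monomials. If every $g$ is the degree of some pointed basis element, then all basis elements are pointed, with distinct degrees.
\end{Lemma}

\begin{proof}
The terms $x^g$ of a basis element $b$ have distinct leading monomials, so $b$ shares its leading monomial with one of them. A pointed basis element of that degree $g$ has the same weight and leading monomial as $b$, and so equals $b$.
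\end{proof}

\section{The Satake basis}

\subsection{Definition and known properties}
Let $\Gr$ be the affine Grassmannian of $G^\vee$. The arrows in the definition of $Q(\ul)$ prescribe exact relative positions, and $\dim Q(\ul)\le d(\ul):=\langle\sum\lambda_j,\rho^\vee\rangle$.

Let $K_\lambda$ be the intersection complex of $\overline{\Gr^\lambda}$, shifted so that it restricts to the dualizing complex of $\Gr^\lambda$. Its cohomology is $V_\lambda$ \cite{MV}. This lies in even degrees, so permuting tensor factors introduces no signs. An invariant in $V^\ul$ is a morphism from a shifted skyscraper sheaf at $L_0$ to $K_{\lambda_1}*\dots*K_{\lambda_n}$. Equivalently, it is a cohomology class of the twisted product of the $K_{\lambda_j}$, with support in the fibre over $L_0$. Restriction to the open stratum identifies $\Inv(\ul)$ with $H^{BM}_{2d(\ul)}(Q(\ul))$. The Satake basis $\B(\ul)$ consists of the classes of the components of dimension $d(\ul)$.

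Replacing $L_0$ by the semi-infinite orbits of the negative unipotent subgroup gives the Mirkovi\'c--Vilonen basis $\M(\ul)$ of the whole of $V^\ul$ \cite{GS1,BGL}. Let $\xi^+,\xi^-\in V_\lambda^*$ extract the coefficients of the highest and lowest weight vectors.

\begin{Theorem}\label{th:BGL}
The following hold up to nonzero scalars.
\begin{enumerate}
\item Let $E$ be a Chevalley generator $e_i$ or $f_i$, let $b\in\M(\ul)$, and let $r$ be maximal with $E^rb\ne0$. Then $E^rb\in\M(\ul)$, and $b$ is determined by $r$ and $E^rb$. Performing this operation with the $e_i$ (resp.\ $f_i$) along a reduced word for $w_0$ yields a highest (resp.\ lowest) weight vector.
\item Contracting the first factor with $\xi^-$, or the last factor with $\xi^+$, sends an element of $\M(\ul)$ to zero or to an element of the basis $\M$ of the remaining factors.
\item $\B(\ul)\subset\M(\ul)$.
\item Cyclic permutation of the tensor factors preserves the Satake bases.
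\end{enumerate}
\end{Theorem}

These are results of \cite{BGL}. Part (i) follows from the $L$-perfectness of $\M(\ul)$, together with the string parametrization of crystals \cite{Li}. Part (ii) follows from the unitriangularity of $\M(\ul)$ with respect to tensor products of such bases. Part (iv) goes back to \cite{FK}.

\subsection{Products}
A \emph{decorated flag} is a $G$-translate of the family $\xi^+=(\xi^+_\lambda)_\lambda$. We normalize $\xi^-$ to be one as well. The stabilizers of $\xi^+$ and $\xi^-$ are the unipotent groups $U^-$ and $U$, and the torus $T$ acts on decorated flags by rescaling. Under the Cartan product in each factor, $R_n$ is the ring of invariant functions of $n$ decorated flags $A_1,\dots,A_n$. It is a domain, graded by $\ul$. We place the flags at the vertices of an $n$-gon.

\begin{Lemma}\label{th:prod}
Let $\phi\in\B(\ul)$ and $\psi\in\B(\um)$.
\begin{enumerate}
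\item The tensor $\phi\otimes\psi$ lies in the Satake basis of $\Inv(\ul,\um)$.
\item The Cartan projection of two adjacent factors sends $\phi$ to a Satake basis element or to zero.
\item If $\ul$ and $\um$ have length $n$, then $\phi\psi\in R_n$ is a nonnegative integer combination of Satake basis elements.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $Z,Z'$ be the components representing $\phi,\psi$. The convolution of the two morphisms is the class of $Z\times Z'$, viewed as a family of polygons which return to $L_0$ in the middle. This gives (i).

The projection $K_\lambda*K_\mu\to K_{\lambda+\mu}$ is the identity over $\Gr^{\lambda+\mu}$, where the convolution map is an isomorphism. So on cycles it restricts to the open set where $L_{j-1}$ and $L_{j+1}$ have relative position $\lambda_j+\lambda_{j+1}$, and forgets $L_j$. This gives (ii).

By (ii), to prove (iii) it suffices to show that the shuffled tensor $\phi\otimes\psi\in\Inv(\lambda_1,\mu_1,\dots,\lambda_n,\mu_n)$ is an effective cycle. Consider the global convolution Grassmannian of \cite{Ka1} for these $2n$ weights, over the line of configurations $(0,s,\dots,0,s)$, $s\in\C$. We allow Hecke types at most the given ones, and we let $\mathcal K$ be the twisted product of the sheaves $K$.

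The pushforward of $\mathcal K$ to the Beilinson--Drinfeld Grassmannian is a fusion product, so up to shift it is an intermediate extension from $s\ne0$ \cite[\S5]{MV}. The morphism $\phi\boxtimes\psi$, defined for $s\ne0$, therefore extends over the line. Its value at $s=0$ is the shuffled tensor, because the cohomology of the fibres is constant.

Now restrict to the open set where all Hecke types are exact, which is smooth over $\C$. Let $\mathcal Q$ be the locus in it where the composite modification is trivial, and put $d=d(\ul)+d(\um)$. The morphism becomes a class in $H^{BM}_{2d+2}(\mathcal Q)$. By factorization it equals $[Z\times Z'\times\C^\times]$ over $s\ne0$. The fibre of $\mathcal Q$ at $s=0$ has dimension at most $d$, so the class is that of the closure of $Z\times Z'\times\C^\times$. Its value at $s=0$ is the intersection of this closure with the Cartier divisor $s=0$, which is effective.
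\end{proof}

Part (iii) extends the positivity theorem for $\C[U]$ in \cite{BKK}, whose proof also uses fusion.

\begin{Lemma}\label{th:glue}
Cut the $n$-gon into two polygons along a diagonal or a side. If $\phi$ and $\psi$ are Satake basis elements involving only the vertices of the first and second polygon respectively, then $\phi\psi$ is a positive multiple of a Satake basis element.
\end{Lemma}

\begin{proof}
After rotation, $\phi\in\Inv(\lambda_1,\dots,\lambda_l)$ and $\psi\in\Inv(\mu_l,\dots,\mu_n,\mu_1)$. The product is obtained from $\phi\otimes\psi$ by two Cartan projections of cyclically adjacent factors, and it is nonzero. Apply Lemma \ref{th:prod} and Theorem \ref{th:BGL}(iv).
\end{proof}

The \emph{frozen variables} are the basis elements of weight $(\omega_i,-w_0\omega_i)$ at the two ends of a side. Let $\U_n$ be the ring obtained from $R_n$ by inverting them. By Lemma \ref{th:glue}, the Satake basis elements divided by frozen monomials form a basis $\B$ of $\U_n$, well defined up to positive scalars. Its structure constants are nonnegative.

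\subsection{Fan seeds}
Fix a vertex $p$. For each side $(j,j+1)$ not containing $p$, let $g_j\in G$ be the element with $A_{j+1}=g_j\xi^-$ and $A_j\in T\cdot g_j\xi^+$. For a weight vector $v\in V_\mu$, define $[v]_j=A_p(g_jv)\in\U_n$. This is multiplicative for the Cartan product.

A \emph{fan} at $p$ is a choice, for each such side, of a maximal chain $C_j$ in the right weak order on the Weyl group. The flags $g_jwB$, $w\in C_j$, join up to form a gallery from $A_{p+1}$ to $A_{p-1}$. Its type $(i_1,\dots,i_N)$ is a concatenation of $n-2$ reduced words for $w_0$. Let $u_1,\dots,u_{n-2}\in U^-$ be the corresponding consecutive blocks of the product $\prod_k\exp(z_kf_{i_k})$. Up to $G\times T^n$, a generic configuration is
\begin{equation}\label{eq:slice}
A_p=\xi^+,\qquad A_{p+1}=\xi^-,\qquad A_{p+j+1}=u_1\cdots u_j\,\xi^- .
\end{equation}
Let $k^+$ be the next index after $k$ with the same letter, if there is one. We recall the cluster structure of Fock--Goncharov and Goncharov--Shen \cite{FG,GS2}; see also \cite{SW}.

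\begin{Theorem}\label{th:fan}
The ring $\U_n$ is an upper cluster algebra of full rank, with homogeneous cluster variables. Every fan gives a seed $t$ of it with the following properties.
\begin{enumerate}
\item Up to scalars and frozen monomials, the mutable variables are the functions $[v_{w\omega_i}]_j$, $w\in C_j$, which are not units. Here $v_{w\omega_i}\in V_{\omega_i}$ is the extremal vector.
\item Up to signs and simultaneous inversion, the $y_k$ are the ratios $z_{k^+}/z_k$.
\item The shifts $t^+$ and $t^-$ are fan seeds at the two vertices adjacent to $p$.
\end{enumerate}
\end{Theorem}

Part (iii) is the description of the Donaldson--Thomas transformation as a rotation composed with the involution $-w_0$. By (ii), the $y_k$ are rational coordinates on the space of configurations of undecorated flags. Hence they generate the Laurent monomials of weight zero.

\begin{Lemma}\label{th:good}
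Fan seeds are good.
\end{Lemma}

\begin{proof}
For $\phi\in\Inv(\lambda,\mu,\nu)$, put $\phi^\flat=(\xi^-\otimes1\otimes\xi^+)\phi\in V_\mu$. The map $\phi\mapsto\phi^\flat$ is injective, and its image is any prescribed weight space for suitable large $\lambda,\nu$. By Theorem \ref{th:BGL}, the elements of $\M(\mu)$ are, up to scalars, exactly the vectors $\phi^\flat$ with $\phi$ in a Satake basis.

The function $\phi(A_{j+1},A_p,A_j)$ equals $[\phi^\flat]_j$ times a frozen monomial. So $[v]_j$ is proportional to an element of $\B$ whenever $v\in\M(\mu)$. Lemma \ref{th:glue}, for the triangle, also shows that Cartan multiplication by a highest weight vector preserves the bases $\M$ up to scalars.

Let $1=\sigma_0<\sigma_1<\dots<\sigma_r$ be a saturated chain in the right weak order. We claim that any Cartan product $v$ of vectors $v_{\sigma_l\omega_i}$ is proportional to an element of $\M$. We use induction on $r$, and by the last paragraph we may discard the factors with $l=0$. Write $\sigma_1=s_a$. Then $s_av$ is such a product for the shorter chain $s_a\sigma_1<\dots<s_a\sigma_r$, so the claim holds for it. Each of its factors is killed by $e_a$. Hence $v$ is proportional to the last nonzero vector $f_a^q(s_av)$, and Theorem \ref{th:BGL}(i) applies.

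A monomial of a fan seed is a frozen monomial times a product of such functions $[v]_j$, one for each triangle $(p,j,j+1)$. Now apply Lemma \ref{th:glue} repeatedly.
\end{proof}

\begin{Lemma}\label{th:string}
For a fan seed and for its opposite, there is a monomial order satisfying the first sentence of Lemma \ref{th:sep}.
\end{Lemma}

\begin{proof}
Rotate so that $p=n$, and restrict to \eqref{eq:slice}. Order monomials lexicographically with $z_1>z_2>\cdots$. The ratios $z_{k^+}/z_k$ are independent and smaller than $1$.

Let $\phi\in\B(\ul)$. Contract its last factor with $\xi^+$ and then its first with $\xi^-$, to obtain a basis vector $\psi_1\in V_{\lambda_2}\otimes\dots\otimes V_{\lambda_{n-1}}$. Then
\[
\phi(A)=\big\langle\xi^-\otimes u_2\xi^-\otimes u_2u_3\xi^-\otimes\cdots,\ u_1^{-1}\psi_1\big\rangle .
\]
By Theorem \ref{th:BGL}(i), the leading coefficient of $u_1^{-1}\psi_1$ is proportional to a basis vector $\psi_1'$, which is a lowest weight vector. Together with the leading exponent it determines $\psi_1$.

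Contraction of the first factor with $\xi^-$ is injective on lowest weight vectors, because $\xi^-$ generates $V_{\lambda_2}^*$ under $U^-$. So it takes $\psi_1'$ to a basis vector $\psi_2$ which determines it. Repeat with $u_2$ and $\psi_2$, and so on. The process ends at a nonzero scalar, so the exponents found are those of the leading monomial of $\phi(A)$. They determine $\phi$. The same conclusion follows for $\B$ after clearing frozen denominators.

Next rotate so that $p=1$. Translating \eqref{eq:slice} by a lift of $w_0$, we may take $A_p=\xi^-$ and read the gallery from its other end. The same argument, with the $e_i$ and the last tensor factor, applies to the lexicographic order with $z_N>z_{N-1}>\cdots$. In this order the ratios $z_{k^+}/z_k$ are larger than $1$. One of the two orders serves for the seed and the other for its opposite.
\end{proof}

\subsection{Cluster monomials}

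\begin{Theorem}\label{th:satake}
Every seed of $\U_n$ is adapted to $\B$. In particular, every cluster monomial in $R_n$ is proportional to the class of an irreducible component of a Satake fibre.
\end{Theorem}

\begin{proof}
Let $t$ be a good seed, and rescale its variables to lie in $\B$. Its monomials with nonnegative exponents are then positive multiples of distinct basis elements. For $b\in\B$ and large $D$, the product $x^Db$ is a linear combination of such monomials. By positivity of the structure constants, $b$ has nonnegative Laurent coefficients. There is thus no cancellation, and we obtain the following.
\begin{equation}\label{eq:nocancel}
\text{If $b$ occurs in a product $f$ of basis elements, then }\supp_tb\subset\supp_tf.
\end{equation}

Fan seeds form a closed set of good seeds, by Theorem \ref{th:fan} and Lemma \ref{th:good}. For such a seed, $J_g$ is proportional to a product of basis elements. Some basis element occurring in it contains the term $x^g$, and is pointed of degree $g$ by \eqref{eq:nocancel}. Lemmas \ref{th:sep} and \ref{th:string}, and the same argument for the opposite seed, show that fan seeds are adapted.

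Now let $\S$ be any closed set of adapted seeds, let $t\in\S$, and let $t'=\mu_kt$. By Lemma \ref{th:step}, $t'$ is good, and a basis element $b$ of degree $g$ in $t$ occurs in $J_g$. By Theorem \ref{th:cluster}(i) and \eqref{eq:add}, $J_g$ is pointed of degree $\varphi(g)$ in $t'$. Applying \eqref{eq:nocancel} in $t'$ and then Lemma \ref{th:edge}, we find that $b$ is pointed of degree $\varphi(g)$ in $t'$. These degrees are distinct. The same argument with $t^-$ treats codegrees, so $t'$ is adapted.
\end{proof}

The Mirkovi\'c--Vilonen basis of $\C[U]$ consists of the functions $u\mapsto\xi^+(uv)$, for $v\in\M(\mu)$ and all $\mu$ \cite{BKK}. The standard cluster structure on $\C[U]$ \cite{BFZ} has as initial variables the flag minors, which are these functions for $v=v_{w\omega_i}$, with $w$ in a maximal chain.

\begin{Corollary}\label{th:MV}
Every cluster monomial of $\C[U]$ is proportional to an element of the Mirkovi\'c--Vilonen basis.
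\end{Corollary}

\begin{proof}
Restrict functions in $R_3$ to the triples $(\xi^-,u^{-1}\xi^+,\xi^+)$. The function $\phi$ becomes $\xi^+(u\phi^\flat)$, so Satake basis elements become multiples of basis elements. The frozen variables of two sides become constants, and a fan seed at the middle vertex becomes the standard seed.

Thus, if $z$ is a cluster monomial of $\C[U]$, then $fz$ is proportional to a basis element for some monomial $f$ in the frozen minors. By Lemma \ref{th:glue}, multiplication by $f$ sends distinct basis elements to multiples of distinct basis elements. So only one basis element occurs in $z$.
\end{proof}

\section{Webs}

\subsection{Reduced webs}
From now on $G=SL_3$. A decorated flag is a vector $v$ and a covector $\xi$, both nonzero, with $\xi(v)=0$. Mark $n$ points clockwise on the boundary of a disc.

A \emph{tensor diagram} is an oriented graph drawn in the disc, whose boundary vertices are marked points and whose other vertices are trivalent sources or sinks. It defines an element of $R_n$. An edge leaving the point $p$ carries $v_p$, an edge entering $p$ is contracted with $\xi_p$, and the trivalent vertices carry the volume form and its dual. We ignore overall signs. A \emph{web} is a diagram without crossings, and its edges at marked points are its \emph{legs}.

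Kuperberg's local relations remove crossings, closed components, and interior faces with two or four sides. Consider also a face which meets the boundary only in one marked point $p$. If it has at most one trivalent vertex, the web is zero. If it has two, we call it an \emph{$H$-face}. We may then erase its three sides and extend the two adjoining edges to $p$ without changing the invariant.

A web with none of these features is \emph{reduced}, or non-elliptic. Exchanging two adjacent parallel arcs does not change its invariant. Reduced webs, up to isotopy and such exchanges, form a basis of $R_n$ \cite{Ku,FS,IY}. The frozen variables are the arcs joining adjacent marked points, and multiplication by one of them adds that arc. We obtain a basis $\W$ of $\U_n$ by dividing by frozen monomials. In this section, goodness and adaptedness refer to $\W$.

\subsection{Intersection numbers}
Let $w$ and $u$ be diagrams. Slide the endpoints of $u$ slightly clockwise along the boundary, and put the two diagrams in general position. Each point where they meet has a \emph{cost}, equal to $2/3$ if $w$ crosses $u$ from right to left and to $1/3$ otherwise. In particular, when two legs at the same marked point cross there, the cost is $2/3$ if both are outgoing or both are incoming, and $1/3$ if not.

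For reduced webs, let $I(w,u)$ be the least total cost over all isotopies. This number was introduced by Shen, Sun and Weng \cite{SSW}. It will play the part of the $R$-matrix degree in \cite{KKKO}.

\begin{Lemma}\label{th:face}
Let $u$ be a reduced web and $w$ a web, in general position, with either one slid clockwise. Let $F$ be a face of $w$. By an isotopy which does not increase the cost, we can arrange the following.
\begin{enumerate}
\item If $F$ is an interior face with at most four sides, or an $H$-face, then $u$ is disjoint from $\overline F$.
\item If $F$ is the bigon between two parallel arcs, then $u\cap F$ consists of segments joining one arc to the other.
\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose that $u$ meets $F$, and so cuts it into regions. Let a region $\Omega$ have $a$ corners at vertices of $u$, and let it meet $\partial F$ in $\beta$ arcs, which contain $c$ trivalent vertices of $w$. Give it the curvature $6\chi(\Omega)-a-3\beta$. By Euler's formula the curvatures add up to $6$. Since $u$ is reduced, the curvature is positive only for a disc with $\beta=1$ and $a\le2$, and then it equals $3-a$.

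Call a disc with $\beta=1$ \emph{removable} if $a+c\le2$ and its arc contains no marked point. It is a bigon between a path in $u$ and a path in $w$, and we can push these paths past each other. Orientations reverse at each trivalent vertex, so the effect on the two crossings at the ends of the bigon is as follows.
\begin{itemize}
\item If $a+c=0$, they disappear.
\item If $a+c=1$, they have equal signs and are replaced by one crossing of the other sign. The cost goes from $2/3$ to $2/3$ or from $4/3$ to $1/3$.
\item If $a+c=2$, they have opposite signs and are replaced by two crossings of opposite signs. The cost is unchanged.
\end{itemize}
Each move lowers the number of vertices of $u$ in $F$, or else preserves it and lowers the number of crossings on $\partial F$. So we may assume that no region is removable.

Then a region has curvature at most $c$, unless it contains a marked point, in which case it has curvature at most $3$. In case (i) the total is at most $4$ or $2+3$, a contradiction. In case (ii) the two marked points lie in regions of curvature $3$, each cut off by a single segment, and all other regions have curvature $0$. The region behind such a segment is either the other end region or has $\beta=2$ and $a=0$. In the second case it ends in another such segment, and (ii) follows by induction.
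\end{proof}

\begin{Proposition}\label{th:I}
The number $I$ depends only on the two basis elements, and extends to $\W\times\W$. If $u,w_1,w_2\in\W$ and $w$ occurs in $w_1w_2$, then
\begin{equation}\label{eq:sub}
I(w,u)\le I(w_1,u)+I(w_2,u),\qquad I(u,w)\le I(u,w_1)+I(u,w_2).
\end{equation}
Equality holds when $w_2$ is a frozen monomial.
\end{Proposition}

\begin{proof}
By Lemma \ref{th:face}(ii), two adjacent parallel arcs may be assumed to cross the same edges of the other web, so exchanging them does not change $I$.

Keep $u$ fixed, draw $w_1$ and $w_2$ with least cost, and superimpose them. Resolve the crossings between $w_1$ and $w_2$ in small discs which avoid $u$. Then delete closed components and remove the forbidden faces one at a time, first moving each off $u$ by Lemma \ref{th:face}(i). The cost never increases, and this proves \eqref{eq:sub} for reduced webs.

If $w_2$ is frozen, then $w$ is the union of $w_1$ and $w_2$. A drawing of it is a drawing of both, which gives equality. We use this additivity to extend $I$ to $\W\times\W$.
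\end{proof}

\subsection{The inductive step}
Call a seed $t$ \emph{sharp} if it is adapted and there is a rational bilinear form $\Lambda$ on $\Z^m$ such that
\begin{equation}\label{eq:compat}
\Lambda(b_k,g)=g_k=-\Lambda(g,b_k)\qquad(k\text{ mutable}),
\end{equation}
and such that, for every monomial $x^D$ of $t$ and every $w\in\W$,
\begin{equation}\label{eq:sharp}
I(w,x^D)=\max_{g\in\supp_tw}\Lambda(g,D),\qquad I(x^D,w)=\max_{g\in\supp_tw}\Lambda(D,g).
\end{equation}
Here we identify $x^D$ with the web proportional to it. By \eqref{eq:compat}, the first maximum is attained at the codegree of $w$ and the second at its degree. The right-hand sides make sense for all elements of $\U_n$, and are valuations: they are additive on products, and on a sum they are at most the larger of the two values.

\begin{Proposition}\label{th:ind}
If $\S$ is a closed set of sharp seeds, then every seed adjacent to a member of $\S$ is sharp.
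\end{Proposition}

\begin{proof}
Let $t\in\S$ and $t'=\mu_kt$. By Lemma \ref{th:step}, $t'$ is good. We regard $\Lambda$ as a form for $t'$. Since the exchange matrix is skew-symmetric, \eqref{eq:mut} shows that it satisfies \eqref{eq:compat} for $t'$ in the basis $e_j'$.

Passing to opposite seeds exchanges the two arguments of $I$ and of $\Lambda$. It also replaces $e_k'$ by $e_k'+b_k$, which does not change the matrix of $\Lambda$. So it suffices to prove that $\W$ is pointed in $t'$ with distinct degrees, and that the second equation in \eqref{eq:sharp} holds for $t'$. Fix $w\in\W$, of degree $g$ in $t$.

\emph{The lower bound.} Let $V=X^D=x^D(1+y_k)^a$ be a monomial of $t'$, where $a=-D_k\ge0$. Define a valuation by $\nu(f)=\max_{h\in\supp_{t'}f}\Lambda(D,h)$. Then $\nu(1+y_k)=a$, so \eqref{eq:mut} gives $\nu(x^h)=\Lambda(D+ab_k,h)$. The vector $D+ab_k$ is the codegree of the web $V$ in $t$. Since $t$ is sharp, we get
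\[
I(V,x^E)=\nu(x^E)\quad\text{for every monomial $x^E$ of $t$.}
\]
Take $E$ large. The webs occurring in $x^Ew$ are then the monomials $x^{E+h}$ with $h\in\supp_tw$. By \eqref{eq:sub}, $\nu(x^{E+h})\le\nu(x^E)+I(V,w)$ for all these $h$. Therefore
\begin{equation}\label{eq:lower}
\nu(w)\le\max_{h\in\supp_tw}\nu(x^h)\le I(V,w).
\end{equation}

\emph{The upper bound.} Let $u$ be a variable of $t$ or of $t^+$, of degree $h$ in $t$. For $j\ne k$ we have $I(x_j,u)=\Lambda(e_j,h)=\Lambda(e_j',\varphi(h))$. Since $u$ belongs to a sharp seed, $I(\,\cdot\,,u)$ is the restriction to $\W$ of a valuation. Apply this valuation to the exchange relation $x_kx_k'=x^{[-b_k]_+}+x^{[b_k]_+}$, in which $x_k$, $x_k'$ and both monomials are webs. Using the sharpness of $t$, we obtain
\[
I(x_k',u)\le\max\big(\Lambda(e_k',h),\Lambda(e_k'+b_k,h)\big)=\Lambda(e_k',h)+[h_k]_+=\Lambda(e_k',\varphi(h)).
\]
By Lemma \ref{th:step}, $w$ occurs in $J_g$. So \eqref{eq:sub} and \eqref{eq:add} give, for every variable $x_j'$ of $t'$,
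\begin{equation}\label{eq:upper}
I(x_j',w)\le\Lambda(e_j',\varphi(g)),
\end{equation}
with equality if $j$ is frozen.

\emph{Conclusion.} By \eqref{eq:mut}, any $h\in\supp_{t'}w$ has the form $\varphi(g)+\sum n_lb_l'$ with $n_l\in\Z$. Combining \eqref{eq:lower} for $V=x_j'$ with \eqref{eq:upper} gives $-n_j\le0$. By Lemma \ref{th:edge}, $w$ is pointed of degree $\varphi(g)$ in $t'$. Finally, for any monomial $V=X^D$, \eqref{eq:sub} and \eqref{eq:upper} give $I(V,w)\le\Lambda(D,\varphi(g))=\nu(w)$, and \eqref{eq:lower} is the reverse inequality.
\end{proof}

\subsection{The initial seed}
Let $t$ be the fan seed at the vertex $1$ with variables
\[
a_i=\xi_1(v_i),\quad c_i=\xi_i(v_1),\quad T_i=\det(v_1,v_i,v_{i+1}),\quad\xi_i(v_{i+1}),\quad\xi_{i+1}(v_i).
\]
The mutable ones are $a_i,c_i$ for $3\le i\le n-1$ and $T_i$ for $2\le i\le n-1$. We have \cite{FG}
\begin{equation}\label{eq:y}
\begin{gathered}
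y_{a_i}=\frac{a_{i-1}T_i}{a_{i+1}T_{i-1}},\qquad
y_{c_i}=\frac{\xi_i(v_{i+1})\,T_{i-1}}{\xi_i(v_{i-1})\,T_i},\\
y_{T_i}=\frac{a_{i+1}\,c_i\,\xi_{i+1}(v_i)}{a_i\,c_{i+1}\,\xi_i(v_{i+1})}.
\end{gathered}
\end{equation}
Rotation and the duality $v\leftrightarrow\xi$ are cluster automorphisms, and they preserve $\W$ and $I$. Let $\rho$ be their composite $v_p\mapsto\xi_{p-1}$, $\xi_p\mapsto v_{p-1}$. The reflection $\sigma$ fixing the vertex $1$ takes $t$ to its opposite. Relabelling the endpoints in a drawing shows that
\begin{equation}\label{eq:sym}
I(w,u)=I(u,\rho w),\qquad I(\sigma w,\sigma u)=I(u,w).
\end{equation}

The seed $t$ is good. Indeed, $T_i^r$ is represented by a triangular piece of the honeycomb lattice with $r$ legs at each vertex of the triangle $(1,i,i+1)$. This piece has a unique proper edge colouring by those three vertices in which each leg is coloured by its endpoint. A monomial is a union of such honeycombs and of arcs along the edges of the triangulation, and this union is reduced.

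\begin{Lemma}\label{th:flow}
The form $\Lambda(e_i,e_j)=I(x_i,x_j)$ satisfies \eqref{eq:compat}, and both equations in \eqref{eq:sharp} hold with $\ge$ in place of $=$.
\end{Lemma}

\begin{proof}
We use versions of the bending and eruption flows of \cite{WZ}. Let $u=x^D$ with $D\ge0$, and let $A$ be a generic configuration. To each edge of $u$ we attach an idempotent $P$ of rank one. For an arc from $p$ to $q$, take $P=v_p\otimes\xi_q/\xi_q(v_p)$. For a honeycomb edge of colour $p$, take the projection onto $v_p$ along the other two vectors of the triangle.

Let $\tau$ be a parameter. Declare that crossing an edge from right to left applies the matrix $H=\tau^{P-1/3}\in SL_3$. The three idempotents at a vertex commute and sum to $1$, so this defines a flat connection on the disc. Slide the ends of $u$ clockwise, and transport the flags $A_p$ to a single face, obtaining a configuration $A(\tau)$. For any diagram $w$, the value $w(A(\tau))$ is computed by inserting $H^{\pm1}$ at the crossings with $u$. These matrices have degrees $2/3$ and $1/3$ in $\tau$, so
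\begin{equation}\label{eq:deg}
\deg_\tau w(A(\tau))\le I(w,u).
\end{equation}

Draw a variable $x_i$ along its edge or inside its triangle, so that it meets $u$ only near the marked points. If it is a tripod in a triangle $(p,q,r)$ carrying a honeycomb, put its centre next to the side $(r,p)$. Its leg from $r$ then crosses the honeycomb legs at $r$, and its leg from $q$ crosses those at $p$.

At every crossing, the vector or covector carried by $x_i$ is an eigenvector of the matrix inserted, with eigenvalue $\tau^{\mathrm{cost}}$. For example, an outgoing leg of $u$ at $p$ has $Hv_p=\tau^{2/3}v_p$ and $\xi_pH^{-1}=\tau^{1/3}\xi_p$. An incoming one has $H^{-1}v_p=\tau^{1/3}v_p$ and $\xi_pH=\tau^{2/3}\xi_p$. So $x_i(A(\tau))$ equals $x_i(A)$ times $\tau$ to the cost of this drawing. By \eqref{eq:deg} the drawing is optimal, and its cost is linear in $D$. Hence
\[
x^g(A(\tau))=\tau^{\Lambda(g,D)}x^g(A).
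\]
As $A$ is generic, \eqref{eq:deg} is the first inequality. If $u$ is frozen it is an equality, since $u$ can be drawn to cross only the legs of $w$ at one point. The inequality therefore extends to frozen denominators.

It remains to compute how the $y_k$ change when $u$ is a single variable. They depend only on undecorated flags, and the matrix on a leg at $p$ fixes the flag at $p$. So frozen variables change nothing.

For $u=a_i$ or $c_i$, the flags $1,\dots,i$ are fixed and the flags $i,\dots,n,1$ all move by $\tau^{-P}$ or $\tau^P$ respectively. Only $y_{a_i}$ and $y_{c_i}$ can change. In their formulas \eqref{eq:y}, the first motion divides $a_{i+1}$ by $\tau$, the second multiplies $\xi_i(v_{i+1})$ by $\tau$, and the other factors stay the same.

For $u=T_i$, the flags $i+1,\dots,n,1$ are fixed and the flags $1,\dots,i$ move by $\tau^{-P}$, where $P$ projects onto $v_1$. This fixes the lines of $v_i$ and $v_{i+1}$, so only $y_{T_i}$ changes. The factor $c_i=\xi_i(v_1)$ in it is multiplied by $\tau$.

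In each case $y_u$ is multiplied by $\tau$ and the other $y_k$ are unchanged. This is the first half of \eqref{eq:compat}. The remaining assertions follow by applying $\sigma$.
\end{proof}

For a mutable variable $x_k$, let $f_k$ be the exponent of the following frozen monomial. It has a factor $\xi_{p-1}(v_p)$ for each leg of $x_k$ leaving $p$, and a factor $\xi_p(v_{p-1})$ for each leg entering $p$.

\begin{Lemma}\label{th:lead}
There is a monomial order satisfying the first sentence of Lemma \ref{th:sep} for $t$ and $\W$. Moreover $\rho x_k$ has degree $f_k-e_k$ in $t$.
\end{Lemma}

\begin{proof}
Introduce points $1'<1<2'<2<\dots<n'<n$ and substitute $\xi_p=v_{p'}\wedge v_p$. This embeds $R_n$ in the ring of invariants of $2n$ vectors. We first check that a reduced web becomes a single reduced web.

At each point $p$, insert $H$-faces one at a time to move the incoming legs in front of the outgoing ones. Consider the faces between adjacent legs which meet the boundary only at $p$. Throughout the process, such a face has at least $3$ trivalent vertices if the legs have equal orientations, at least $2$ if they are in the desired order, and at least $4$ otherwise. Indeed, an insertion creates a face with $2$ vertices and adds one vertex to each neighbour. So every face that is closed off has at least $6$ sides.

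Next attach to the $r$ incoming legs a honeycomb with $r$ legs at $p'$ and $r$ legs at $p$. This performs the substitution. It adds $3$ vertices to each face between incoming legs, and one vertex to the face before the first outgoing leg. The result is reduced.

Write $v_p^1,v_p^2,v_p^3$ for the coordinates. Compare two monomials of the same weight at the first point where they differ. The larger is the one with fewer factors $v^3$ there, or in case of a tie with fewer factors $v^2$. Distinct reduced webs of vectors have distinct leading monomials \cite{KK,B+}. (The lexicographically first colouring of the legs determines the web \cite{KK}. It is weakly decreasing at each marked point, since an increase would produce a face with one vertex. So no other colouring gives the same monomial or a larger one.)

The leading monomial of $\det(v_p,v_q,v_r)$, for $p<q<r$, is $v_p^1v_q^2v_r^3$. So those of $y_{a_i}$, $y_{c_i}$ and $y_{T_i}$ are
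\[
\frac{v_{i-1}^3}{v_{i-1}^2}\cdot\frac{v_i^2}{v_i^3},\qquad
\frac{v_{i-1}^2}{v_{i-1}^1}\cdot\frac{v_{i'}^1}{v_{i'}^2},\qquad
\frac{v_{i'}^2}{v_{i'}^1}\cdot\frac{v_i^1}{v_i^2}.
\]
They are independent and smaller than $1$.

Finally, $\rho a_i=\xi_{i-1}(v_n)$, $\rho c_i=\xi_n(v_{i-1})$, and
\[
\pm\rho T_i=\xi_{i-1}(v_i)\,\xi_n(v_{i'})-\xi_{i-1}(v_{i'})\,\xi_n(v_i),
\]
where the first term leads. In all three cases $x_k\cdot\rho x_k$ has the same weight and leading monomial as $x^{f_k}$. The cluster variable $\rho x_k$ is pointed, so its degree is $f_k-e_k$.
\end{proof}

\begin{Theorem}\label{th:web}
For $G=SL_3$, every seed of $\U_n$ is sharp. In particular, every cluster monomial in $R_n$ is proportional to a reduced web.
\end{Theorem}

\begin{proof}
Lemma \ref{th:lead} shows that $t^+=\rho t$, and applying $\sigma$ gives $t^-=\rho^{-1}t$. So the seeds $\rho^dt$ form a closed set. By Proposition \ref{th:ind} it suffices to prove that $t$ is sharp.

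For any variable $x_j$ and any mutable $x_k$, we claim that
\[
\Lambda(e_j,e_k)+\Lambda(e_k,e_j)=\Lambda(e_j,f_k).
\]
Use the drawings of Lemma \ref{th:flow}. The right side is the sum of the costs of all pairs consisting of a leg of $x_j$ and a leg of $x_k$ at a common marked point. If $j\ne k$, each such pair crosses in exactly one of the two drawings on the left side. If $j=k$, both sides are $4/3$ for an arc and $2$ for a tripod.

By \eqref{eq:sym}, it follows that $I(x_j,\rho x_k)=\Lambda(e_k,e_j)=\Lambda(e_j,f_k-e_k)$. Thus $I(x_j,u)=\Lambda(e_j,\deg u)$ for every factor $u$ of $J_g$. By \eqref{eq:sub}, a web $w$ occurring in $J_g$ satisfies $I(x_j,w)\le\Lambda(e_j,g)$ for all $j$. Its support lies in $g+\sum\Z b_k$ by homogeneity, so by Lemma \ref{th:flow} all its exponents are $\preceq g$. One such $w$ contains the term $x^g$, and is therefore pointed of degree $g$.

By Lemmas \ref{th:sep} and \ref{th:lead}, every element of $\W$ arises in this way, from a unique $g$. Then \eqref{eq:sub} gives $I(x^D,w)\le\Lambda(D,g)$, and Lemma \ref{th:flow} gives equality. Applying $\sigma$ yields the statements about codegrees and the first equation in \eqref{eq:sharp}.
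\end{proof}

\subsection{Comparison with the Grassmannian}
The homogeneous coordinate ring of $\Gr(3,n)$ is the subring of $R_n$ consisting of the functions of the vectors $v_p$ alone. The reduced webs in it are the non-elliptic webs of \cite{FP}.

\begin{Corollary}\label{th:FP}
Every cluster monomial for Scott's cluster structure on $\Gr(3,n)$ is proportional to a non-elliptic web.
\end{Corollary}

\begin{proof}
Put $Q_i=\det(v_{i-1},v_i,v_{i+1})$ and $P_i=\det(v_1,v_2,v_i)$. Starting from $t$, mutate at $c_3,\dots,c_{n-1}$ and then at $a_3,\dots,a_{n-1}$, in this order. Each exchange is a three-term Pl\"ucker relation, and replaces $c_i$ by $Q_i$ or $a_i$ by $P_{i+1}$. Applying \eqref{eq:mut} to \eqref{eq:y}, we find that in the resulting seed
\[
y_{P_i}=\frac{P_{i-1}T_i}{P_{i+1}T_{i-1}}\quad(4\le i\le n-1),\qquad
y_{T_i}=\frac{P_{i+1}T_{i-1}Q_{i+1}}{P_iT_{i+1}Q_i}\quad(3\le i\le n-2).
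\]
Freezing the other variables and discarding those involving covectors gives Scott's initial seed \cite{Sc}. So the cluster monomials of $\Gr(3,n)$ are cluster monomials of $\U_n$, and Theorem \ref{th:web} applies.
\end{proof}

\begin{Remark}\label{rem:scalar}
The scalars in Corollaries \ref{th:MV} and \ref{th:FP} can be determined. In each case the basis is a $\Z$-basis of the integral coordinate ring, which remains a domain modulo every prime, and the initial variables are basis elements up to sign. Products of basis elements are thus primitive, so the initial monomials are basis elements up to sign.

Let $z=cb$ be a cluster monomial, with $b$ in the basis. For large $D$, the product $x^Dz$ is an integer combination of distinct initial monomials, and one coefficient is $1$. Since $x^Db$ is primitive, $c=\pm1$. In $\C[U]$ the flag minors are themselves basis elements \cite{BKK}, and positivity gives $c=1$.
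\end{Remark}

\end{document}
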